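\documentclass[11pt,leqno]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\R^n}
\newcommand{\Rp}{\R^{n\times n}_+}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\Ap}{\mathcal{A}_p}
\newcommand{\Cp}{\mathcal{C}_p}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Om}{\Omega}
\newcommand{\tOm}{\tilde{\Omega}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\vn}{\vec{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\weakc}{\rightharpoonup}
\newcommand{\weakcs}{\overset{*}{\rightharpoonup}}
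\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title{Relaxation of nonlinear elastic energies allowing for cavitation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Ball's variational model for cavitation. The deformations lie in $W^{1,p}$ with $n-1<p<n$, preserve the orientation, do not interpenetrate, and may open cavities anywhere without paying a surface energy. It has been known since the work of Ball and Murat that the elastic energy is then not lower semicontinuous, even when it is polyconvex. We compute its relaxation in every dimension. It is an integral functional whose density is given by a cell formula over cavitating maps. The stored energy blows up under compression, and no convexity assumption is made on it or on its envelope. We also compute the relaxation as a function of both deformation and porosity, and we treat incompressible materials and a model for nematic elastomers. The main tool is a cut-off lemma that preserves the sign of the determinant and the non-interpenetration condition. It is obtained by lifting the deformation through a self-similar immersion of a perforated half-space.
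\end{abstract}

\section{Introduction}

When a piece of rubber is pulled in all directions, voids appear in its interior once the tension exceeds a critical value \cite{GeLi59}. This is called \emph{cavitation}, and it often precedes the fracture of the material. Ball \cite{Ball82} showed that it can be explained within hyperelasticity. One minimizes
\begin{equation}\label{eq:Iintro}
 I(u)=\int_\Om W(Du(x))\,\dd x
\end{equation}
among deformations $u\in W^{1,p}(\Om,\Rn)$ with $\det Du>0$ a.e., where $\Om\subset\Rn$ is the reference configuration. A typical stored energy is
\begin{equation}\label{eq:model}
 W(F)=|F|^p+H(\det F),
\end{equation}
with $H$ convex, superlinear at infinity and tending to infinity at zero. If $p<n$, a map that opens a hole at a point can have finite energy, and for large stretches it has less energy than the homogeneous deformation.

This very fact destroys the direct method. By filling the body with small copies of a cavitating map, Ball and Murat \cite{BaMu84} showed that $I$ is not weakly lower semicontinuous, although \eqref{eq:model} is polyconvex. The existence theories developed since then modify the problem so as to rule out this microstructure. M\"uller and Spector \cite{MuSp95}, who introduced the non-interpenetration condition (INV) for $p>n-1$, add a surface energy; see also \cite{HeMo10,CaDoHe25}. Sivaloganathan and Spector \cite{SiSp00} prescribe finitely many cavitation points. One can also forbid cavitation altogether and work in the class $\Ap$ of \cite{BaHeMo17}. The usual response to a lack of lower semicontinuity, namely to compute the relaxed energy, has not been available.

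Let us recall what is known about relaxation. For integrands with $p$-growth, the relaxation of \eqref{eq:Iintro} is obtained by replacing $W$ with its quasiconvexification $W^{qc}$ \cite{Dacorogna82}. Conti and Dolzmann \cite{CoDo15} proved the same formula for energies that blow up as $\det F\to0$, provided that $p\ge n$ and $W^{qc}$ is polyconvex. Mora-Corral and Oliva \cite{MoOl19}, whose work is our starting point, extended it to $p>n-1$ and to nematic elastomers. They have two main hypotheses: $W^{qc}$ is polyconvex, and there is no cavitation. At the other extreme, if $p<n$ and only $\det Du>0$ is imposed, then every Sobolev map is a weak limit of admissible ones \cite{KoRiWi15}, and the physical constraints are lost in the limit. The relaxation from smooth maps studied in \cite{Marcellini86,BoFoMa98} is a different problem, since there the approximating maps do not cavitate and the integrand is finite.

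The obstacle is the lower bound. To compare a sequence $u_j\weakc Fx$ with a cell formula, one has to give $u_j$ the boundary values $Fx$. The usual cut-off $\eta u_j+(1-\eta)Fx$ keeps neither the sign of the determinant nor the injectivity. The polyconvexity assumption in \cite{CoDo15,MoOl19} serves to avoid this step. Cut-offs that preserve invertibility were constructed in \cite{BeKr16,BeKa15} for planar maps that are bi-Lipschitz or quasiconformal.

In this paper we allow for cavitation and we make no convexity assumption. Let $n\ge2$ and $n-1<p<n$. We work in the class $\Cp$ of maps with $\det Du>0$ a.e.\ and nonnegative degree. It contains $\Ap$ and, under an injective Dirichlet condition, it is exactly the class of orientation-preserving maps satisfying (INV). We prove that the relaxation of $I$ in this class is
\begin{equation}\label{eq:mainintro}
 \int_\Om W^{cav}(Du(x))\,\dd x,\qquad W^{cav}(F):=\inf\fint_{B(0,1)}W(Dv)\,\dd x,
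\end{equation}
where the infimum runs over the $v\in\Cp$ that equal $Fx$ outside the ball (Theorem \ref{th:main}). To our knowledge this is new even for \eqref{eq:model} in dimension two. The envelope $W^{cav}$ is in general smaller than $W^{qc}$, because the growth of $W$ in the determinant disappears.

The relaxed material is porous, and we identify its energy also as a function of the porosity. If $\det Du_j\weakc\vt$ along the approximating sequence, then $\vt\le\det Du$, and $1-\vt/\det Du$ is the volume fraction of microscopic voids. We show that the relaxation in the pair $(u,\vt)$ is $\int_\Om W^*(Du,\vt)\,\dd x$, where $W^*$ is given by \eqref{eq:mainintro} with a constraint on the mean of $\det Dv$. For incompressible materials, the constraint $\det Du=1$ relaxes to $\det Du\ge1$ (Theorem \ref{th:incomp}). Along the way we show that every map in $\Cp$ of finite energy can be approximated, strongly and in energy, by countably piecewise affine maps in $\Cp$ (Theorem \ref{th:density}).

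We now describe the cut-off on which everything rests. Suppose that $u$ is uniformly close to the identity and that $\iota$ is an orientation-preserving local diffeomorphism. Even if $\iota$ is far from injective, there is a map $v$ close to the identity such that $\iota\circ v=u\circ\iota$. It has positive determinant, and its energy density is comparable to that of $u$ as long as $D\iota$ has bounded distortion. Where $\iota$ expands lengths by a large factor, $v$ is closer to the identity than $u$ by that factor. We would therefore like an $\iota$ on the half-space $\{x_n>0\}$ that is the identity for $x_n\ge1$, stays at bounded distance from the identity, and expands by $1/x_n$ near the boundary. Then $v$ would join $u$ to the identity. Such an $\iota$ would be a covering of $\Rn$, so it cannot exist. But it does exist, by immersion theory, once we remove a small ball from each Whitney cube. The holes left in the reference configuration are then closed to points, at which $v$ opens cavities. This has bounded cost because $p<n$.

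Lifting a map through an immersion of a punctured manifold is the first step of Kirby's torus trick \cite{Kirby69}. The use of hyperbolic geometry, in order to reach the identity at the boundary with bounded distortion, is due to Sullivan \cite{Sullivan79}. In those works the punctures are filled by a Schoenflies theorem. Here cavitation takes its place, and the inverse of $u$ is never used. Given the cut-off, the lower bound follows by the blow-up method of \cite{FoMu92}. The upper bound follows by using the cut-off in the opposite direction, to make $u$ affine near its Lebesgue points.

Three limitations should be mentioned. Our recovery sequences have cavities, so we do not compute the relaxation within $\Ap$ when $W^{qc}$ is not polyconvex. The choice $\vt=\det Du$ gives instead the relaxation when the total volume of the voids is required to vanish in the limit. The incompressible result is stated without boundary conditions. Finally, in the application to nematic elastomers (Theorem \ref{th:nematic}) the director lies in $W^{1,s}$ with $s>n$.

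The paper is organized as follows. Section \ref{se:notation} fixes the notation. In Section \ref{se:class} we define the class $\Cp$ and study the operations that preserve it. Section \ref{se:envelope} contains the assumptions on $W$ and the definition of its envelopes. Section \ref{se:cutoff} is the central one, and proves the cut-off lemma. The lower and upper bounds are established in Sections \ref{se:lower} and \ref{se:upper}, and the relaxation theorems in Section \ref{se:relax}.

\section{General notation}\label{se:notation}

Throughout, $n\ge2$ and $n-1<p<n$. We write $B(x,r)$ for the open ball, $B_r=B(0,r)$, and $U\Subset V$ if $\bar U$ is a compact subset of $V$. The set of matrices with positive determinant is $\Rp$, and $SL(n)$ is the set of those with determinant one. The cofactor matrix of $F$ is $\cof F$, and $\adj F$ is its transpose. We write $Fx$ also for the map $x\mapsto Fx$. The Lebesgue measure of $A$ is $|A|$, and $\fint_A$ is the mean over $A$. The letters $c,C$ denote positive constants that may change from line to line.

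We identify $\Z^{n-1}$ with $\Z^{n-1}\times\{0\}\subset\Rn$ and set $\TT=\R^{n-1}/\Z^{n-1}$. A function or a set is \emph{$m$-periodic} if it is invariant under the translations in $m\Z^{n-1}$. A \emph{test function} in an open set is a Lipschitz function with compact support in it, extended by zero.

For $u\in W^{1,p}_{loc}$ we put
\[
 u_{x,r}(z):=\frac{u(x+rz)-u(x)}{r}.
\]
For a.e.\ $x$, we have $u_{x,r}\to Du(x)z$ in $W^{1,p}_{loc}(\Rn,\Rn)$ as $r\to0$.

For $0\le t<1$, the radial map that opens a cavity of radius $t$ is
\begin{equation}\label{eq:kappa}
 \kappa_t(x):=\big(t^n+(1-t^n)|x|^n\big)^{1/n}\frac{x}{|x|}\ \text{ if }0<|x|\le1,\qquad \kappa_t(x):=x\ \text{ if }|x|\geq1 .
\end{equation}
In $B_1$ it satisfies $\det D\kappa_t=1-t^n$ and $|D\kappa_t(x)|\le C/|x|$, with $C$ depending only on $n$.

\section{Class $\Cp$}\label{se:class}

In this section $\Om$ is any open subset of $\Rn$. We first define the class $\Cp$ and compare it with the classes of \cite{BaHeMo17,MuSp95}. Then we show that it is preserved by the operations needed later.

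\subsection{Definition and first properties}

It is convenient to use an averaged form of the degree.

\begin{lemma}\label{le:degree}
Let $u\in W^{1,p}_{loc}(\Om,\Rn)$ and let $\phi$ be a test function in $\Om$. There is a unique $d(u,\phi)\in L^{n/(n-1)}(\Rn)$ such that
\begin{equation}\label{eq:degree}
 \int_{\Rn}d(u,\phi)\Div g\,\dd y=-\int_\Om\cof Du\cdot\big(g(u)\otimes D\phi\big)\,\dd x\qquad\text{for all }g\in C^1_c(\Rn,\Rn).
\end{equation}
It is linear in $\phi$, depends only on the values of $u$ in $\spt D\phi$, and has the following properties.
\begin{enumerate}[a)]
\item $\|d(u,\phi)\|_{L^{n/(n-1)}}\le C\int_\Om|\cof Du|\,|D\phi|\,\dd x$.
\item If $u_j\weakc u$ in $W^{1,p}_{loc}$, then $d(u_j,\phi)\weakc d(u,\phi)$ in $L^{n/(n-1)}$.
\item If $u$ maps a.e.\ point of $\spt D\phi$ into a compact convex set, then $d(u,\phi)=0$ outside that set.
\item If $|u-\id|\le\ve$ a.e., then $d(u,\phi)(y)=\phi(y)$ for a.e.\ $y$ with $\dist(y,\spt D\phi)>\ve$.
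\end{enumerate}
\end{lemma}

\begin{proof}
Identity \eqref{eq:degree} determines the gradient of $d(u,\phi)$. This gives the uniqueness and \emph{c)}. If $u$ is smooth, Piola's identity and the area formula show that
\[
 d(u,\phi)(y)=\sum_{u(x)=y}\phi(x)\operatorname{sgn}\det Du(x)
\]
satisfies \eqref{eq:degree}, and \emph{a)} is the Sobolev inequality in $BV$. Since $p>n-1$, the cofactors are weakly continuous in $L^{p/(n-1)}_{loc}$, so the right-hand side of \eqref{eq:degree} is weakly continuous in $u$. By mollification we obtain the existence and \emph{a)} in general, and then \emph{b)}.

It suffices to prove \emph{d)} for smooth $u$. All preimages of $y$ lie in $\bar B(y,\ve)$, and $\phi$ is constant on a slightly larger ball. If that constant is not zero, the larger ball lies in $\Om$ and $u$ has degree one on it at $y$.
\end{proof}

For each $a\in\Om$ and a.e.\ $r<\dist(a,\partial\Om)$, the trace of $u$ on $\partial B(a,r)$ is in $W^{1,p}$, hence continuous. Thus Brouwer's degree $\deg(u,B(a,r),\cdot)$ is defined. Its integral formula \cite[Prop.\ 2.1]{MuSp95} shows that
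\begin{equation}\label{eq:radial}
 d(u,\phi)=-\int_0^\infty\psi'(r)\deg(u,B(a,r),\cdot)\,\dd r\qquad\text{if }\phi(x)=\psi(|x-a|).
\end{equation}

\begin{definition}
$\Cp(\Om)$ is the set of $u\in W^{1,p}_{loc}(\Om,\Rn)$ such that $\det Du>0$ a.e.\ and $d(u,\phi)\ge0$ a.e.\ for every test function $\phi\ge0$ in $\Om$.
\end{definition}

\begin{lemma}\label{le:mult}
Let $u\in\Cp(\Om)$. For every test function $\phi\ge0$ and every $f\in C_c(\Rn)$ with $f\ge0$,
\begin{equation}\label{eq:mult}
 \int_\Om\phi\,f(u)\det Du\,\dd x\le\int_{\Rn}f\,d(u,\phi)\,\dd y .
\end{equation}
Moreover, for each $a\in\Om$ and a.e.\ $r<\dist(a,\partial\Om)$, the map $u$ sends a.e.\ point of $B(a,r)$ into the convex hull of $u(\partial B(a,r))$. In particular, $u$ is locally bounded.
\end{lemma}

\begin{proof}
For fixed $f$, the right-hand side of \eqref{eq:mult} is a positive functional of $\phi$, so it equals $\int\phi\,\dd\mu$ for a Radon measure $\mu$. Fix a test function $\psi\ge0$ in $\Rn$ with integral one. For a.e.\ $x$,
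\[
 \frac{\dd\mu}{\dd x}(x)=\lim_{r\to0}\frac1{r^n}\int\psi\Big(\frac{\cdot-x}{r}\Big)\dd\mu=\lim_{r\to0}\int_{\Rn}f(u(x)+ry)\,d(u_{x,r},\psi)(y)\,\dd y .
\]
The last integrand is nonnegative. Restricting it to a large ball and using Lemma \ref{le:degree}\,\emph{b)}, we see that the limit is at least $f(u(x))\det Du(x)$. This proves \eqref{eq:mult}.

By \eqref{eq:radial}, for a.e.\ $r$ and all $f$ as above we have
\[
 \int_{B(a,r)}f(u)\det Du\,\dd x\le\int_{\Rn} f\deg(u,B(a,r),\cdot)\,\dd y .
\]
The degree vanishes outside the convex hull of $u(\partial B(a,r))$, and the second claim follows.
\end{proof}

The class $\Ap$ of \cite{BaHeMo17,MoOl19} consists of the maps in $W^{1,p}$, with positive and integrable Jacobian, for which equality always holds in \eqref{eq:mult}. Thus $\Ap\subset\Cp$, and the defect in \eqref{eq:mult} measures the voids. In particular, Lipschitz maps with $\det Du>0$ a.e.\ are in $\Cp$.

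Recall from \cite{MuSp95} that $u$ satisfies (INV) if the following holds for each $a$ and a.e.\ $r$: outside $u(\partial B(a,r))$, the function $\deg(u,B(a,r),\cdot)$ is nonzero at the image of a.e.\ point of $B(a,r)$, and is zero at the image of a.e.\ other point. The next result is used only to interpret the class and to locate the deformed configuration.

\begin{proposition}\label{pr:INV}
Let $\Om\Subset\tOm$ be open sets and let $b:\tOm\to\Rn$ be bi-Lipschitz with $\det Db>0$ a.e. Let $u\in W^{1,p}_{loc}(\tOm,\Rn)$ satisfy $\det Du>0$ a.e.\ and $u=b$ a.e.\ in $\tOm\setminus\Om$. Then $u\in\Cp(\tOm)$ if and only if $u$ satisfies {\rm(INV)} in $\tOm$. In that case $u$ is injective a.e.\ and $u(x)\in b(\Om)$ for a.e.\ $x\in\Om$.
\end{proposition}

\begin{proof}
Under (INV), the degrees in \eqref{eq:radial} take only the values $0$ and $1$ \cite[Lemma 3.5]{MuSp95}. So $d(u,\phi)\ge0$ when $\phi$ is a radially decreasing mollifier with any centre. By superposition and Lemma \ref{le:degree}\,\emph{a)}, the same holds for every $\phi\ge0$.

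Conversely, let $u\in\Cp(\tOm)$, and let $N(A,y)$ be the multiplicity of $u|_A$ in the area formula. If $0\le\phi_0\le1$ is a test function equal to one near $\bar\Om$, then $d(u,\phi_0)=d(b,\phi_0)\le\chi_{b(\tOm)}$. Apply \eqref{eq:mult} to $\phi$ and $\phi_0-\phi$ with $\phi$ radial, and let $\phi_0\nearrow1$. For each $a$ and a.e.\ $r$ we get
\[
 N(B(a,r),\cdot)\le\deg(u,B(a,r),\cdot)\le\chi_{b(\tOm)}-N(\tOm\setminus B(a,r),\cdot)\qquad\text{a.e.}
\]
Since $\det Du>0$ a.e., preimages of null sets are null, and all the claims follow.
\end{proof}

In $\Cp$, weak convergence to an affine map is locally uniform.

\begin{lemma}\label{le:uniform}
Let $F\in\R^{n\times n}$ and let $u_j\in\Cp(\Om)$ satisfy $u_j\weakc Fx$ in $W^{1,p}_{loc}$. Then $u_j\to Fx$ in $L^\infty_{loc}(\Om,\Rn)$ and, for every test function $\phi\ge0$,
\[
 \limsup_{j\to\infty}\int_\Om\phi\det Du_j\,\dd x\le\det F\int_\Om\phi\,\dd x .
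\]
\end{lemma}

\begin{proof}
Let $B(a,2r)\Subset\Om$. By Fubini's theorem, we can choose radii $r_j\in(r,2r)$ as in Lemma \ref{le:mult} such that, on $\partial B(a,r_j)$, the function $u_j-Fx$ is bounded in $W^{1,p}$ and tends to zero in $L^p$. As $p>n-1$, it tends to zero uniformly there. By the convex hull property,
\[
 \limsup_{j\to\infty}\|u_j-Fx\|_{L^\infty(B(a,r))}\le3|F|r .
\]
Covering a compact set with small balls gives the first claim. For the second, use \eqref{eq:mult} with $f=1$ on a large ball, and Lemma \ref{le:degree}\,\emph{b)}.
\end{proof}

\subsection{Cut-and-paste and composition}

\begin{lemma}\label{le:operations}
\begin{enumerate}[a)]
\item If every point of $\Om$ has a neighbourhood $U$ with $u\in\Cp(U)$, then $u\in\Cp(\Om)$.
\item If $u_j\in\Cp(\Om)$, $u_j\weakc u$ in $W^{1,p}_{loc}$ and $\det Du>0$ a.e., then $u\in\Cp(\Om)$.
\item If $u\in\Cp(\Om)$ and $\rho:\Om'\to\Om$ is a locally bi-Lipschitz homeomorphism with $\det D\rho>0$ a.e., then $u\circ\rho\in\Cp(\Om')$.
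\item If $u\in\Cp(\Om)$ takes values in a compact subset of a ball $B$, and $\Psi:B\to\Rn$ is a smooth orientation-preserving embedding, then $\Psi\circ u\in\Cp(\Om)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part \emph{a)} follows with a partition of unity, and \emph{b)} from Lemma \ref{le:degree}\,\emph{b)}. A change of variables in \eqref{eq:degree} gives $d(u\circ\rho,\phi\circ\rho)=d(u,\phi)$, hence \emph{c)}.

For \emph{d)}, take a closed ball $B'\subset B$ that contains the values of $u$; then $d(u,\phi)=0$ outside $B'$. Apply \eqref{eq:degree} to a field that equals $(\adj D\Psi)\,g\circ\Psi$ near $B'$. Its divergence there is $\det D\Psi\,(\Div g)\circ\Psi$. Hence $d(\Psi\circ u,\phi)$ is $d(u,\phi)\circ\Psi^{-1}$, extended by zero.
\end{proof}

The next lemma lifts a map close to the identity through an immersion.

\begin{lemma}\label{le:lift}
For each $\Lambda\ge1$ there are $\ve_0,C>0$ with the following property. Let $U'\subset U$ be open sets with $B(x,1/\Lambda)\subset U$ for all $x\in U'$. Let $\iota\in C^\infty(U,\Rn)$ satisfy
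\[
 |D\iota|+|D^2\iota|\le\Lambda,\qquad\det D\iota\ge1/\Lambda .
\]
Let $u\in\Cp(\Om)$, with $\iota(U')\subset\Om$ and $|u-\id|\le\ve\le\ve_0$. Then there is a unique map $v$ on $U'$ such that
\[
 \iota\circ v=u\circ\iota,\qquad|v-\id|\le C\ve\qquad\text{a.e.}
\]
It belongs to $\Cp(U')$, and $Dv=D\iota(v)^{-1}\,Du(\iota)\,D\iota$ a.e.
\end{lemma}

\begin{proof}
By the inverse function theorem there are $r_0,r_1,C>0$, depending only on $\Lambda$ and $n$, with the following property. For $x\in U'$, the map $\iota$ is injective in $B(x,2r_0)$ and has a $C$-Lipschitz inverse $\sigma_x:B(\iota(x),r_1)\to B(x,r_0)$. For $\ve_0$ small, the only possible definition is $v(x)=\sigma_x(u(\iota(x)))$. Near any $x_0\in U'$ we then have $v=\sigma_{x_0}\circ u\circ\iota$, and Lemma \ref{le:operations} applies.
\end{proof}

We call $v$ the \emph{lift} of $u$ through $\iota$. We now show that a hole in the reference configuration can be closed to a point.

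\begin{lemma}\label{le:hole}
Let $0<2\tau<t<1$ and let $v\in\Cp(B_2\setminus\bar B_\tau)$ satisfy $|v-\id|\le\tau/4$. If $D(v\circ\kappa_t)\in L^p(B_1\setminus\{0\})$, then $v\circ\kappa_t\in\Cp(B_2)$.
\end{lemma}

\begin{proof}
The map $v\circ\kappa_t$ is bounded, so it is in $W^{1,p}_{loc}(B_2,\Rn)$, and its Jacobian is positive a.e. Let $\phi\ge0$ be a test function in $B_2$. By Lemma \ref{le:degree}\,\emph{a)} and dominated convergence, we may assume that $\phi$ equals a constant $k$ near $0$. Let $\psi=\phi\circ\kappa_t^{-1}$ outside $\bar B_t$ and $\psi=k$ in $\bar B_t$. Let $\bar v=\id+\chi\,(v-\id)$, where $0\le\chi\le1$ is smooth, vanishes near $\bar B_\tau$ and equals one outside $B_{5\tau/4}$. A change of variables gives
\[
 d(v\circ\kappa_t,\phi)=d(\bar v,\psi).
\]
By Lemma \ref{le:degree}\,\emph{d)}, this function equals $k\ge0$ in $B_{7\tau/4}$.

Now take a test function $0\le\psi_0\le1$ in $B_{3\tau/2}$ with $\psi_0=1$ in $B_{4\tau/3}$. Then $\psi-k\psi_0\ge0$ is supported where $\bar v=v$, and
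\[
 d(\bar v,\psi)=d(v,\psi-k\psi_0)+k\,d(\bar v,\psi_0).
\]
The first term is nonnegative. The second vanishes outside $\bar B_{7\tau/4}$, again by Lemma \ref{le:degree}\,\emph{d)}.
\end{proof}

Taking $v=\id$ shows that $\kappa_t\in\Cp(\Rn)$.

\begin{definition}
Let $u\in\Cp(\Om)$, let $U\subset\Om$ be open and bounded, and let $\ve>0$. An \emph{$\ve$-modification of $u$ in $U$} is a map $\tilde u\in\Cp(\Om)$ such that $\tilde u=u$ outside $U$, $\tilde u-u\in W^{1,p}_0(U,\Rn)$ and $|\tilde u-u|\le\ve$ a.e.
\end{definition}

\section{Energy densities and their envelopes}\label{se:envelope}

The cut-off uses only the following property of the stored energy.

\begin{definition}
A Borel function $w:\Rp\to[1,\infty)$ is a \emph{weight} if $w(F)\ge c|F|^p$ and there is $q\in[p,n)$ such that, for every $\Lambda\ge1$,
\begin{equation}\label{eq:weight}
 w(AFB)\le C_\Lambda\,|B|^q\,w(F)
\end{equation}
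for all $A,F,B\in\Rp$ with $|A|\le\Lambda$ and $\det A,\det B\in[1/\Lambda,\Lambda]$.
\end{definition}

In view of the application to nematic elastomers, we let $W$ depend also on the position $y$ in the deformed configuration. The bound $W\ge1$ below is only a normalization.

\begin{enumerate}
\item[(W)] $W:\Rp\times\Rn\to[1,\infty)$ is continuous, $W(\cdot,0)$ is a weight, and $W(F,0)\to\infty$ as $\det F\to0$. There is a bounded nondecreasing function $h$, with $h(t)\to0$ as $t\to0$, such that
\[
 W(F,y)\le\big(1+h(|y-y'|)\big)W(F,y')\qquad\text{for all }F,y,y'.
\]
\end{enumerate}
The statements that involve the porosity also require superlinear growth:
\begin{enumerate}
\item[(S)] $W(F,0)/\det F\to\infty$ as $\det F\to\infty$.
\end{enumerate}
Under (S) we have $\det F\le C\,W(F,y)$, and sequences of bounded energy have equiintegrable Jacobians.

Condition (W) holds for every continuous $W(F)\geq1$ that is comparable to
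\[
 1+|F|^p+|\cof F|^r+H(\det F),\qquad 1\le r<\tfrac{n}{n-1},
\]
where $H\ge0$ is convex, $H(t)\to\infty$ as $t\to0$, and $H(2t)+H(t/2)\le C(1+H(t))$. This includes the usual energies of cavitation theory, with power or logarithmic volumetric terms. It also includes the growth conditions of \cite{MoOl19} when $p<n$.

For $F\in\Rp$ and a bounded open set $U$, let
\[
 \T(F,U):=\{v\in\Cp(\Rn):\ v=Fx\text{ a.e.\ outside }U\}.
\]

\begin{definition}\label{de:envelope}
For $F\in\Rp$, $t\in\R$ and $y\in\Rn$ we set
\begin{align*}
 W^{cav}(F,y)&:=\inf\Big\{\fint_{B_1}W(Dv,y)\,\dd x:\ v\in\T(F,B_1)\Big\},\\
 W^*(F,t,y)&:=\lim_{\ve\searrow0}\ \inf\Big\{\fint_{B_1}W(Dv,y)\,\dd x:\ v\in\T(F,B_1),\ \Big|\fint_{B_1}\det Dv\,\dd x-t\Big|<\ve\Big\}.
\end{align*}
\end{definition}

The covering argument of \cite{BaMu84} lets us insert a competitor wherever a deformation is affine.

\begin{lemma}\label{le:insert}
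Let $u\in\Cp(\Om)$ be affine, with gradient $F$, in a bounded open set $U'\subset\Om$. Let $v\in\T(F,U)$, where $|\partial U|=0$. For every $\ve>0$ there is an $\ve$-modification $\tilde u$ of $u$ in $U'$ such that
\[
 \fint_{U'}f(D\tilde u)\,\dd x=\fint_Uf(Dv)\,\dd x\qquad\text{for every Borel }f\ge0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{le:mult}, $\zeta:=v-Fx$ is bounded. Cover almost all of $U'$ with disjoint sets $x_i+r_i\bar U\subset U'$ such that $r_i\|\zeta\|_{L^\infty}\le\ve$, and put
\[
 \tilde u(x)=u(x)+\sum_ir_i\,\zeta\Big(\frac{x-x_i}{r_i}\Big).
\]
The series converges in $W^{1,p}_0(U',\Rn)$. The maps given by the partial sums are in $\Cp(\Om)$ by Lemma \ref{le:operations}\,\emph{a)}, and so is $\tilde u$ by Lemma \ref{le:operations}\,\emph{b)}.
\end{proof}

In particular, $B_1$ can be replaced in Definition \ref{de:envelope} with any bounded open $U$ such that $|\partial U|=0$.

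\begin{proposition}\label{pr:envelope}
Let $W$ satisfy {\rm(W)}.
\begin{enumerate}[a)]
\item $W^{cav}$ is upper semicontinuous, $W^*$ is Borel, and $W^{cav}(F,y)\le W^*(F,t,y)$.
\item $W^{cav}(\cdot,0)$ is a weight.
\item $W^*(F,t,y)$ is finite if and only if $0<t\le\det F$.
\item $W^{cav}(F,y)\le C|F|^q$ whenever $\det F\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{a)} Let $v\in\T(F,B_1)$ have finite energy. Then $F'F^{-1}v\in\T(F',B_1)$. By \eqref{eq:weight} and dominated convergence, its energy and its mean Jacobian are continuous in $(F',y)$. Hence both infima in Definition \ref{de:envelope} are upper semicontinuous. The inequality is clear.

\emph{b)} Jensen's inequality gives $W^{cav}(F,0)\ge c|F|^p$. If $v\in\T(F,B_1)$, then $x\mapsto Av(Bx)$ is in $\T(AFB,B^{-1}B_1)$. So \eqref{eq:weight} passes to $W^{cav}$.

\emph{c)} Inequality \eqref{eq:mult}, with $\phi=1$ near $\bar B_1$, gives $\fint_{B_1}\det Dv\le\det F$ for every $v\in\T(F,B_1)$. If $\fint_{B_1}\det Dv<\ve$, then $\det Dv<2\ve$ in at least half of $B_1$. Thus $W^*=\infty$ for $t>\det F$ and for $t\le0$. For the remaining $t$, take $v=F\kappa_\sigma$ with $(1-\sigma^n)\det F=t$. Then $\det Dv=t$ in $B_1$, and \eqref{eq:weight} gives $W(Dv,y)\le C_t|F|^q|x|^{-q}$, which is integrable. The choice $t=1$ proves \emph{d)}.
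\end{proof}

For the polyconvex energy \eqref{eq:model} we have $W^{qc}=W$, while \emph{d)} shows that $W^{cav}(\lambda I)$ grows at most like $\lambda^p$.

\section{Cut-off}\label{se:cutoff}

In this section we join a map of $\Cp$ that is close to an affine map to that affine map, at a small cost in energy. We first construct the immersion, then make the cut-off across a hyperplane, and finally across a closed hypersurface.

We use the $h$-principle for immersions of open manifolds, due to Hirsch \cite{Hirsch61}. The relative form below is a case of Gromov's theorem; see \cite[Sect.\ 7.2]{ElMi02}.

\begin{theorem}\label{th:hirsch}
Let $M$ be $\Rn$ or $\TT\times\R$. Let $X\subset\TT\times\R$ be open, and let $X_0\subset X$ be relatively closed, with smooth boundary, and possibly empty. Assume that no component of $X\setminus X_0$ is relatively compact in $X$. Let $g:X\to M$ be smooth and $G:X\to\Rp$ continuous, with $G=Dg$ near $X_0$. Then there is a smooth $f:X\to M$ with $\det Df>0$ such that $(f,Df)$ is homotopic to $(g,G)$, as a map into $M\times\Rp$, by a homotopy that is stationary near $X_0$.
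\end{theorem}

Let $a=(0,\dots,0,\frac34)$. To each point $z\in2^{-k}(a+\Z^{n-1})$, with $k\ge0$ an integer, we associate the radius $r_z=2^{-k}/10$. The balls $B(z,2r_z)$ are disjoint, and those of level $k$ are compactly contained in $\{2^{-k-1}<x_n<2^{-k}\}$. We write $\ell(x)=\min\{x_n,1\}$.

\begin{proposition}\label{pr:immersion}
Let $0<\tau<1$. There are a $1$-periodic set $P\subset\bigcup_{k\ge0}2^{-k}(a+\Z^{n-1})$, a constant $L$ and a smooth map
\[
 \iota:U:=\{x_n>0\}\setminus\bigcup_{z\in P}\bar B(z,\tau r_z/2)\to\Rn
\]
such that $\iota-\id$ is $1$-periodic and vanishes for $x_n\ge1$, and
\begin{equation}\label{eq:iota}
 |\iota-\id|\le L,\qquad\ell\,|D\iota|+\ell^2|D^2\iota|\le L,\qquad\ell^n\det D\iota\ge1/L\qquad\text{in }U .
\end{equation}
\end{proposition}

\begin{proof}
We apply Theorem \ref{th:hirsch} three times.

First take $X=\TT\times\R$, $X_0=\varnothing$, $M=\Rn$, $g=0$ and $G=I$. We obtain an immersion $f_0:\TT\times\R\to\Rn$ such that $Df_0$ is homotopic to the constant $I$ in $\Rp$.

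Next take $X=(\TT\times\R)\setminus\{a\}$, $X_0=\{x_n\le\frac12\}\cup\{x_n\ge1\}$ and $M=\Rn$. The set $X\setminus X_0$ is connected and, because of the puncture, it is not relatively compact in $X$. Let $g$ be a smooth map equal to $f_0(x)$ near $\{x_n\ge1\}$ and to $f_0(2x)$ near $\{x_n\le\frac12\}$. The differentials of both maps are homotopic to $I$, so they can be joined across the slab by a continuous $G$ with values in $\Rp$. We obtain an immersion $f:X\to\Rn$ that equals $f_0(x)$ near $\{x_n=1\}$ and $f_0(2x)$ near $\{x_n=\frac12\}$. Define
\[
 \gamma(x):=f(2^kx)\qquad\text{for }2^{-k-1}\le x_n\le2^{-k},\quad k\ge0 .
\]
The pieces match near the interfaces, so $\gamma$ is smooth away from the points $z$, and it is $1$-periodic. By compactness and scaling, outside the balls $B(z,\tau r_z/2)$ we have
\[
 |\gamma|+x_n|D\gamma|+x_n^2|D^2\gamma|\le C,\qquad x_n^n\det D\gamma\ge c .
\]
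Hence there is $k_0\ge2$ such that, outside those balls,
\begin{equation}\label{eq:perturb}
 x_n^n\det(sI+D\gamma)\ge c/2\qquad\text{for }0\le s\le1\text{ and }x_n\le2^{1-k_0}.
\end{equation}
We set $\iota=\id+\gamma$ for $x_n\le2^{-k_0}$, and $\iota=\id$ for $x_n\ge1$.

It remains to join these two maps. Take
\[
 X=\big(\TT\times(2^{-k_0}-\eta,\infty)\big)\setminus\{a\},\qquad X_0=X\cap\big(\{x_n\le2^{-k_0}\}\cup\{x_n\ge1\}\big),\qquad M=\TT\times\R,
\]
with $\eta>0$ small. Let $g=\id+\chi(x_n)\gamma$, where $\chi=1$ near $(-\infty,2^{-k_0}]$ and $\chi=0$ for $x_n\ge2^{-k_0}+\eta$. On $\{x_n=2^{-k_0}\}$, the differential $I+D\gamma$ is homotopic to $D\gamma$ by \eqref{eq:perturb}, hence to $I$. So a suitable $G$ exists, and we obtain an immersion $X\to M$ that is homotopic to $g$ relative to a neighbourhood of $X_0$. Lifting the homotopy to $\Rn$, we write this immersion as the identity plus a $1$-periodic map, which equals $\gamma$ near $\{x_n=2^{-k_0}\}$ and zero near $\{x_n=1\}$. This defines $\iota$ in the remaining slab.

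Let $P$ consist of the points of level $0$ and of all levels $k\ge k_0$. The bounds \eqref{eq:iota} hold for $x_n\le2^{-k_0}$ by the estimates on $\gamma$, and for $x_n\ge2^{-k_0}$ by compactness.
\end{proof}

Let $Q_m=(0,m)^{n-1}$.

\begin{lemma}\label{le:flat}
Let $w$ be a weight and $0<\delta<1$. There are $\ve_0,C>0$ and $K>3$ with the following property. Let $m\in\N$ and $u\in\Cp(\{|x_n|<K\})$ be such that $u-\id$ is $m$-periodic, $|u-\id|\le\ve_0$ and $w(Du)\in L^1(Q_m\times(-K,K))$. Then there is $v\in\Cp(\{|x_n|<K\})$ such that $v-\id$ is $m$-periodic, $|v-\id|\le1$, and
\begin{gather}
 v=u\ \text{ for }x_n>2,\qquad v=\id\ \text{ for }x_n<0,\nonumber\\
 \int_{Q_m\times(0,2)}w(Dv)\,\dd x\le C\int_{Q_m\times(-K,K)}w(Du)\,\dd x,\label{eq:flatenergy}\\
 \det Dv\ge(1-\delta)\essinf\det Du\qquad\text{a.e.\ in }\{0<x_n<2\}.\label{eq:flatdet}
\end{gather}
\end{lemma}

\begin{proof}
Fix $\tau>0$ with $(3\tau)^n\le\delta/2$. Take $P,L,\iota$ from Proposition \ref{pr:immersion} and put $K=L+3$. The constants below do not depend on $m$ or $u$.

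\emph{Step 1: the lift.} Let
\[
 U':=\{0<x_n<3\}\setminus\bigcup_{z\in P}\bar B(z,\tau r_z).
\]
For $x\in U'$ we have $B(x,c\,\ell(x))\subset U$. By \eqref{eq:iota}, the rescaled maps $\xi\mapsto\iota(x+\ell(x)\xi)$ satisfy the assumptions of Lemma \ref{le:lift} in a fixed ball and with a fixed $\Lambda$. If $\ve_0$ is small, the local lifts exist, and they agree on overlaps by uniqueness. They define $v_0\in\Cp(U')$ with
\[
 \iota\circ v_0=u\circ\iota,\qquad|v_0-\id|\le C\ve_0\,\ell .
\]
By uniqueness again, $v_0-\id$ is $m$-periodic and $v_0=u$ for $x_n>2$. We have $Dv_0=A\,Du(\iota)\,B$, with
\[
 A=\big(\ell\,D\iota(v_0)\big)^{-1},\qquad B=\ell\,D\iota .
\]
By \eqref{eq:iota}, these two matrices and their inverses are bounded, and $|AB-I|\le C\ve_0$. Therefore, for $\ve_0$ small,
\begin{equation}\label{eq:v0}
 w(Dv_0)\le C\,w(Du)\circ\iota,\qquad\det Dv_0\ge(1-\delta/2)\,(\det Du)\circ\iota .
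\end{equation}

For $k\ge0$, let $U'_k=U'\cap\{2^{-k}\le x_n<2^{1-k}\}$. There $\det D\iota\ge c\,2^{kn}$. The preimages in $U'_k$ of a point $y$ lie in $\bar B(y,L)$, and they are $c\,2^{-k}$-separated because of the local injectivity of $\iota$. As $U_k'$ has thickness $2^{-k}$, there are at most $C2^{k(n-1)}$ of them. The area formula, applied modulo $m\Z^{n-1}$, gives
\begin{equation}\label{eq:levels}
 \int_{U'_k\cap(Q_m\times\R)}w(Dv_0)\,\dd x\le C\,2^{-k}\int_{Q_m\times(-K,K)}w(Du)\,\dd x .
\end{equation}
The right-hand side is summable in $k$.

\emph{Step 2: the holes.} Fix $z\in P$, and conjugate $v_0$ by the similarity that takes $B(z,r_z)$ to $B_1$. We obtain a map, still called $v_0$, in $\Cp(B_2\setminus\bar B_\tau)$. It satisfies $|v_0-\id|\le\tau/4$ if $\ve_0$ is small. For $t\in(2\tau,3\tau)$ and $x\in B_1$ we have $|x|^n\ge|\kappa_t(x)|^n-t^n\ge c\,(|\kappa_t(x)|-t)$. Hence, by \eqref{eq:weight},
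\[
 \int_{B_1}w(D(v_0\circ\kappa_t))\,\dd x\le C\int_{B_1}\frac{w(Dv_0(\kappa_t(x)))}{|x|^q}\,\dd x\le C\int_{B_1\setminus B_t}\frac{w(Dv_0(\xi))}{(|\xi|-t)^{q/n}}\,\dd\xi .
\]
Since $q<n$, integration in $t$ shows that there is $t\in(2\tau,3\tau)$ with
\begin{equation}\label{eq:holeenergy}
 \int_{B_1}w(D(v_0\circ\kappa_t))\,\dd x\le C\int_{B_1\setminus B_\tau}w(Dv_0)\,\dd x .
\end{equation}
By Lemma \ref{le:hole}, $v_0\circ\kappa_t\in\Cp(B_2)$. We make this replacement around every $z\in P$, choosing $t$ in an $m$-periodic way, and we keep $u$ for $x_n>2$. This gives a map $v\in\Cp(\{0<x_n<K\})$. Estimate \eqref{eq:flatenergy} follows from \eqref{eq:levels} and \eqref{eq:holeenergy}. Estimate \eqref{eq:flatdet} follows from \eqref{eq:v0} and $\det D\kappa_t\ge1-\delta/2$. Moreover, $|v-\id|\le\ell$ if $\ve_0$ is small.

\emph{Step 3: the hyperplane.} Set $v=\id$ for $x_n\le0$. Since $|v(x)-x|\le|x_n|$, and $Dv$ is locally in $L^p$ up to $\{x_n=0\}$, we have $v\in W^{1,p}_{loc}$. Let $\phi\ge0$ be a test function and $\sigma>0$. Write $\phi=\phi_1+\phi_2$ with $\phi_1,\phi_2\ge0$, where $\phi_1$ vanishes near $\{x_n=0\}$ and $\phi_2$ is supported in $\{|x_n|\le\sigma\}$. Then $d(v,\phi_1)\ge0$. By Lemma \ref{le:degree}\,\emph{c)}, $d(v,\phi_2)=0$ in $\{|y_n|>2\sigma\}$. Letting $\sigma\to0$, we get $d(v,\phi)\ge0$ a.e.
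\end{proof}

The periodicity in Lemma \ref{le:flat} allows us to transplant it to a hypersurface diffeomorphic to $\TT$. We fix, once and for all, an open set $T$ with $0\in T\Subset B_1$ whose boundary is such a hypersurface. One can take a disc if $n=2$, and obtain $T$ by successive revolutions if $n\ge3$.

\begin{proposition}\label{pr:cutoff}
Let $w$ be a weight, $F\in\Rp$ and $0<\delta<1$. Let $T'$ be a bounded open set with $T\Subset T'$. Let $u_j\in\Cp(T')$ satisfy
\[
 u_j\to Fx\ \text{ in }L^1(T',\Rn),\qquad\sup_j\int_{T'}w(Du_j)\,\dd x<\infty .
\]
Then, for $j$ large, there are $v_j\in\Cp(T')$ and compact sets $S_j\subset T'\setminus\bar T$ such that $v_j$ coincides with $u_j$ or with $Fx$ in each component of $T'\setminus S_j$, and
\[
 \int_{S_j}w(Dv_j)\,\dd x\to0,\qquad\det Dv_j\ge(1-\delta)\essinf_{T'}\det Du_j\quad\text{a.e.\ in }S_j .
\]
Moreover, we can require either one of the following.
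\begin{enumerate}[a)]
\item $v_j=u_j$ in $T$, and $v_j=Fx$ outside a compact subset of $T'$.
\item $v_j=Fx$ in $T$, $v_j=u_j$ outside a compact subset of $T'$, and $\|v_j-u_j\|_{L^\infty(T')}\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:weight} we may replace $u_j$ with $F^{-1}u_j$, so we assume $F=I$. By Lemma \ref{le:uniform}, $u_j\to\id$ locally uniformly. Using hypersurfaces parallel to $\partial T$, we find an orientation-preserving embedding $\Phi$ of $\TT\times(-3,3)$ onto a shell compactly contained in $T'\setminus\bar T$. We choose it so that $x_n$ increases towards $T$ in case \emph{a)}, and away from $T$ in case \emph{b)}. We regard $\Phi$ as a $1$-periodic immersion.

Let $\hat u_j\in\Cp(\{|x_n|<1\})$ be the lift of $u_j$ through $\Phi$. Then $\hat u_j-\id$ is $1$-periodic, $\ve_j:=\|\hat u_j-\id\|_{L^\infty}\to0$, and $w(D\hat u_j)$ is bounded in $L^1(Q_1\times(-1,1))$. Choose integers $m_j\to\infty$ with $m_j\ve_j\to0$. Let $K$ be the constant of Lemma \ref{le:flat} for $\delta/2$. By averaging, there is $t_j\in(-\frac12,\frac12)$ such that
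\[
 \int_{Q_1\times(t_j-K/m_j,\,t_j+K/m_j)}w(D\hat u_j)\,\dd x\le\frac C{m_j}.
\]
Conjugate $\hat u_j$ by the similarity $x\mapsto m_j(x-t_je_n)$, apply Lemma \ref{le:flat} with $m=m_j$, and undo the similarity. We obtain $\hat v_j\in\Cp(\{|x_n|<1\})$, equal to $\hat u_j$ for $x_n>t_j+2/m_j$ and to $\id$ for $x_n<t_j$. The difference $\hat v_j-\id$ is $1$-periodic and tends to zero uniformly, and
\[
 \int_{Q_1\times(t_j,\,t_j+2/m_j)}w(D\hat v_j)\,\dd x\le\frac C{m_j}.
\]

Put $S_j=\Phi(\TT\times[t_j,t_j+2/m_j])$. Define $v_j=\Phi\circ\hat v_j\circ\Phi^{-1}$ near $S_j$, and extend it by $u_j$ on one side of $S_j$ and by $\id$ on the other. By Lemma \ref{le:operations}, $v_j\in\Cp(T')$ for $j$ large. The two conjugations by $\Phi$ change $w$ by a bounded factor, and they change the Jacobian by a factor that tends to one uniformly. All the claims follow.
\end{proof}

\section{Compactness and lower bound}\label{se:lower}

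From now on, $\Om$ is a bounded Lipschitz domain. The admissible set $\B$ is either of the following.
\begin{enumerate}
\item[(B1)] We set $\tOm=\Om$. Given a possibly empty Borel set $\Gamma\subset\partial\Om$ and $u_0:\Gamma\to\Rn$, the set $\B$ consists of the $u\in\Cp(\Om)\cap W^{1,p}(\Om,\Rn)$ with trace $u_0$ on $\Gamma$.
\item[(B2)] Given $\tOm$ and $b$ as in Proposition \ref{pr:INV}, the set $\B$ consists of the maps in $\Om$ whose extension by $b$ is in $\Cp(\tOm)$. Equivalently, the extension is in $W^{1,p}_{loc}$, has positive Jacobian and satisfies (INV).
\end{enumerate}
Case (B1) is the setting of \cite{MoOl19} with cavitation allowed, and (B2) is the pure displacement problem for injective deformations. In both cases we regard the elements of $\B$ as maps in $\Cp(\tOm)$, and modifications in $\Om$ preserve $\B$. For $u\in\B$ and $\vt\in L^1(\Om)$ we define
\begin{gather*}
 I(u)=\int_\Om W(Du,u)\,\dd x,\qquad I^{cav}(u)=\int_\Om W^{cav}(Du,u)\,\dd x,\\
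 I^*(u,\vt)=\int_\Om W^*(Du,\vt,u)\,\dd x .
\end{gather*}
The three functionals are infinite for $u\in L^1(\Om,\Rn)\setminus\B$.

\begin{proposition}\label{pr:lower}
Let $W$ satisfy {\rm(W)}. Let $u_j\to u$ in $L^1(\Om,\Rn)$ with $\sup_jI(u_j)<\infty$. Then $u\in\B$ and
\[
 I^{cav}(u)\le\liminf_{j\to\infty}I(u_j).
\]
If, in addition, {\rm(S)} holds and $\det Du_j\weakc\vt$ in $L^1(\Om)$, then $I^*(u,\vt)\le\liminf_{j\to\infty}I(u_j)$.
\end{proposition}

\begin{proof}
We prove both inequalities at once; for the first, ignore every reference to $\vt$. By coercivity, $u_j\weakc u$ in $W^{1,p}(\Om,\Rn)$. Passing to a subsequence, we assume that the lower limit is a limit and that $W(Du_j,u_j)\,\dd x\weakcs\mu$ in the sense of measures in $\Om$.

\emph{Step 1: blow-up.} For a.e.\ $x_0\in\Om$, put $F=Du(x_0)$, $y_0=u(x_0)$, $t=\vt(x_0)$ and $e=\frac{\dd\mu}{\dd x}(x_0)$. As $r\to0$ we have $u_{x_0,r}\to Fx$, and the rescalings around $x_0$ of $\mu$ and $\vt\,\dd x$ converge to $e\,\dd x$ and $t\,\dd x$. A diagonal argument gives $r_k\to0$ and $j_k\to\infty$ such that the maps
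\[
 \bar u_k(x):=\frac{u_{j_k}(x_0+r_kx)-y_0}{r_k}
\]
belong to $\Cp(B_2)$, converge to $Fx$ in $L^1(B_2,\Rn)$, and satisfy
\[
 W(D\bar u_k,y_0+r_k\bar u_k)\,\dd x\weakcs e\,\dd x,\qquad\det D\bar u_k\,\dd x\weakcs t\,\dd x\qquad\text{in }B_2 .
\]
By Lemma \ref{le:uniform}, the $\bar u_k$ are uniformly bounded in $B_1$. So, by (W), the weight $w:=W(\cdot,y_0)$ satisfies $w(D\bar u_k)\,\dd x\weakcs e\,\dd x$ in $B_1$.

Since $w(G)\to\infty$ as $\det G\to0$, the integrals $\int_{B_1}\det D\bar u_k\,\dd x$ stay away from zero. Lemma \ref{le:uniform} then gives $\det F>0$. As this holds for a.e.\ $x_0$, Lemma \ref{le:operations}\,\emph{b)} shows that $u\in\B$.

\emph{Step 2: comparison with the cell formula.} Let $T'$ be a smooth open set with $T\Subset T'\Subset B_1$. Proposition \ref{pr:cutoff}\,\emph{a)} yields maps $v_k$ which, extended by $Fx$, belong to $\T(F,T')$. They satisfy
\begin{gather*}
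 \limsup_{k\to\infty}\int_{T'}w(Dv_k)\,\dd x\le e\,|T'|+w(F)\,|T'\setminus T|,\\
 \limsup_{k\to\infty}\Big|\int_{T'}\det Dv_k\,\dd x-t\,|T'|\Big|\le(t+\det F)\,|T'\setminus T| .
\end{gather*}
In the second estimate we used that $\det Dv_k\le Cw(Dv_k)$ in $S_k$, by (S). The cell formulas do not depend on the domain. So, letting $|T'\setminus T|\to0$, we obtain $W^{cav}(F,y_0)\le e$ and $W^*(F,t,y_0)\le e$. We conclude by integrating in $x_0$, since $\mu(\Om)\le\lim_jI(u_j)$.
\end{proof}

\section{Recovery sequence}\label{se:upper}

By Proposition \ref{pr:envelope}\,\emph{d)}, it can happen that $I^{cav}(u)$ is finite while $I(u)$ is not. Hence, unlike in \cite{CoDo15,MoOl19}, we cannot leave $u$ unchanged on a small remaining set. We instead make $u$ piecewise affine in almost all of the domain. The first lemma does so in most of it.

\begin{lemma}\label{le:step}
Let $w$ be a weight, $u\in\Cp(\tOm)$, and $U\subset\tOm$ a bounded open set with $w(Du)\in L^1(U)$. Let $f\in L^1(U,\R^N)$ and $0<\ve<1$. Then there are an $\ve$-modification $\tilde u$ of $u$ in $U$, and finitely many sets $T_i=x_i+r_iT\Subset U$ with disjoint closures, such that:
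\begin{enumerate}[a)]
\item $\tilde u(x)=u(x_i)+Du(x_i)(x-x_i)$ in $T_i$;
\item $r_i(1+|Du(x_i)|)<\ve$ and $\fint_{T_i}|f-f(x_i)|\,\dd x<\ve$;
\item $\int_R\big(w(D\tilde u)+|f|\big)\,\dd x<\ve$, where $R=U\setminus\bigcup_i\bar T_i$;
\item $\det D\tilde u\ge(1-\ve)\essinf_U\det Du$ a.e.\ in $U$.
\end{enumerate}
The points $x_i$ can be taken outside any given null set.
\end{lemma}

\begin{proof}
Let $\eta>0$ be small, and fix a smooth open $T'$ with $T\Subset T'\Subset B_1$ and $|T'\setminus T|<\eta|T'|$. For a.e.\ $x\in U$ and every sequence $r\to0$, the maps $u_{x,r}$ satisfy the assumptions of Proposition \ref{pr:cutoff} with $F=Du(x)$. We use case \emph{b)} with $\delta=\ve$, and scale back. For all small $r$ we obtain an $\ve$-modification $\tilde u$ of $u$ that differs from $u$ only in a compact subset of $x+rT'$. It satisfies \emph{a)}, \emph{b)} and \emph{d)} with $(x,r)$ in place of $(x_i,r_i)$. On $A=x+r(T'\setminus T)$ it satisfies
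\begin{align*}
 \int_Aw(D\tilde u)\,\dd z&\le\int_Aw(Du)\,\dd z+w(Du(x))\,|A|+\eta\,|rT'|\\
 &\le3\int_Aw(Du)\,\dd z+\eta\,|rT'| .
\end{align*}
The last inequality holds for small $r$ if $x$ is a Lebesgue point of $w(Du)$.

By Vitali's theorem, finitely many disjoint sets $x_i+r_i\overline{T'}\subset U$ of this kind cover $U$ up to a set of measure $\eta|U|$. We perform the modification in each of them. Then $|R|\le2\eta|U|$ and
\[
 \int_Rw(D\tilde u)\,\dd x\le3\int_Rw(Du)\,\dd x+\eta|U| .
\]
This gives \emph{c)} if $\eta$ is small enough.
\end{proof}

We say that a map is \emph{piecewise affine} in $U$ if it is affine in each of countably many disjoint open sets that cover almost all of $U$. In Lemma \ref{le:step} and in the next theorem, $\tOm$ can be any open set.

\begin{theorem}\label{th:density}
Let $w$ be a weight, $u\in\Cp(\tOm)$, and $U\subset\tOm$ a bounded open set with $w(Du)\in L^1(U)$. For every $0<\ve<1$ there is an $\ve$-modification $\tilde u$ of $u$ in $U$ that is piecewise affine in $U$ and satisfies
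\[
 \int_U\big(|D\tilde u-Du|^p+|w(D\tilde u)-w(Du)|\big)\,\dd x<\ve,\qquad\essinf_U\det D\tilde u\ge(1-\ve)\essinf_U\det Du .
\]
\end{theorem}

\begin{proof}
Let $0<\eta<\ve$ and $\ve_k=2^{-k}\eta$. Set $u_0=u$ and $R_0=U$. For $k\ge1$, apply Lemma \ref{le:step} to $u_{k-1}$ in $R_{k-1}$, with tolerance $\ve_k$ and $f=f_{k-1}$, where $f_k:=(Du_k,w(Du_k))$. Call $u_k$ the new map and $R_k$ the new remainder. By \emph{a)}--\emph{c)} and $w(F)\ge c|F|^p$,
\[
 |R_k|\le\ve_k,\qquad\|f_k-f_{k-1}\|_{L^1(U)}\le C\ve_k .
\]
Outside $R_k$, the map $u_k$ is piecewise affine and is not changed in later steps. Hence $u_k$ converges, uniformly and weakly in $W^{1,p}$, to a map $\tilde u$ that is piecewise affine in $U$ and has positive Jacobian. By Lemma \ref{le:operations}\,\emph{b)}, it is an $\eta$-modification of $u$ in $U$. The bound on its Jacobian follows from \emph{d)} and $\prod_k(1-\ve_k)\ge1-\eta$.

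Finally, $(D\tilde u,w(D\tilde u))$ is within $C\eta$ of $(Du,w(Du))$ in $L^1(U)$. As $\eta\to0$ along a sequence, the functions $|D\tilde u|^p\le Cw(D\tilde u)$ are therefore equiintegrable, and so $D\tilde u\to Du$ in $L^p(U)$. It suffices to take $\eta$ small.
\end{proof}

\begin{proposition}\label{pr:upper}
Let $W$ satisfy {\rm(W)} and let $I^{cav}(u)<\infty$. Then there are $u_j\in\B$ with $u_j-u\in W^{1,p}_0(\Om,\Rn)$, $\|u_j-u\|_{L^\infty}\to0$ and
\[
 \limsup_{j\to\infty}I(u_j)\le I^{cav}(u).
\]
If {\rm(S)} holds and $I^*(u,\vt)<\infty$, the same is true with $I^*(u,\vt)$ in place of $I^{cav}(u)$, and with $\det Du_j\weakc\vt$ in $L^1(\Om)$.
\end{proposition}

\begin{proof}
We prove the second statement. For the first, replace $W^*$ with $W^{cav}$ and omit everything that concerns $\vt$.

Let $e=W^*(Du,\vt,u)\in L^1(\Om)$ and $w=W^{cav}(\cdot,0)$. By Proposition \ref{pr:envelope} and (W), $w$ is a weight and $w(Du)\le Ce$. Given $\ve\in(0,1)$, apply Lemma \ref{le:step} in $U=\Om$ with $f=(e,\vt)$. We obtain $\tilde u$, the sets $T_i$ and the remainder $R$. We now modify $\tilde u$ in each of these sets, and call the result $u_\ve$.

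In $T_i$ we insert a nearly optimal competitor for $W^*(Du(x_i),\vt(x_i),u(x_i))$. Lemma \ref{le:insert} gives an $\ve$-modification with
\[
 \fint_{T_i}W(Du_\ve,u(x_i))\,\dd x\le e(x_i)+\ve,\qquad\Big|\fint_{T_i}\det Du_\ve\,\dd x-\vt(x_i)\Big|<\ve .
\]
Since $|u_\ve-u(x_i)|\le2\ve$ in $T_i$, Lemma \ref{le:step}\,\emph{b)} yields
\begin{equation}\label{eq:Ti}
\begin{gathered}
 \int_{T_i}W(Du_\ve,u_\ve)\,\dd x\le(1+h(2\ve))\int_{T_i}(e+2\ve)\,\dd x,\\
 \Big|\int_{T_i}(\det Du_\ve-\vt)\,\dd x\Big|\le2\ve|T_i| .
\end{gathered}
\end{equation}

In $R$ we first use Theorem \ref{th:density} to make the map piecewise affine, with the integral of $w$ at most $2\ve$. Then, in each affine piece, with gradient $F$, we insert a competitor for which the mean of $W(\cdot,0)$ is at most $2w(F)$. These countably many insertions have summable energy, so they converge in $W^{1,p}$ and, by Lemma \ref{le:operations}\,\emph{b)}, they define a modification. Thus
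\begin{equation}\label{eq:R}
 \int_R\big(W(Du_\ve,u_\ve)+\det Du_\ve+|\vt|\big)\,\dd x\le C\ve .
\end{equation}

The map $u_\ve$ is a $3\ve$-modification of $u$ in $\Om$, so $u_\ve\in\B$. By \eqref{eq:Ti} and \eqref{eq:R}, $\limsup_{\ve\to0}I(u_\ve)\le\int_\Om e\,\dd x$. The same estimates show that $\det Du_\ve\to\vt$ in the sense of distributions, because each $T_i$ has diameter at most $2\ve$. By (S), this convergence is weak in $L^1(\Om)$.
\end{proof}

\section{Relaxation}\label{se:relax}

We can now state the main result.

\begin{theorem}\label{th:main}
Let $n\ge2$ and $n-1<p<n$. Let $W$ satisfy {\rm(W)}, and let $\B$ be as in {\rm(B1)} or {\rm(B2)}.
\begin{enumerate}[a)]
\item $I^{cav}$ is the lower semicontinuous envelope of $I$ in $L^1(\Om,\Rn)$.
\item If {\rm(S)} holds, then for all $u\in L^1(\Om,\Rn)$ and $\vt\in L^1(\Om)$,
\[
 I^*(u,\vt)=\inf\Big\{\liminf_{j\to\infty}I(u_j):\ u_j\in\B,\ u_j\to u\text{ in }L^1,\ \det Du_j\weakc\vt\text{ in }L^1\Big\}.
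\]
\item Assume that $I$ is not identically infinite and, in case {\rm(B1)}, that $\mathcal H^{n-1}(\Gamma)>0$. Then $I^{cav}$ attains its minimum, which equals $\inf I$. Its minimizers are exactly the limits of minimizing sequences of $I$. One of them minimizes $I$ if and only if $W(Du,u)=W^{cav}(Du,u)$ a.e.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts \emph{a)} and \emph{b)} are Propositions \ref{pr:lower} and \ref{pr:upper}. Under the assumptions of \emph{c)}, minimizing sequences of $I$ are bounded in $W^{1,p}$ by Poincar\'e's inequality, so they are relatively compact in $L^1$. The claims then follow from \emph{a)} and $W^{cav}\le W$.
\end{proof}

Take $W=W(F)$ and $\Gamma=\varnothing$. Evaluating $I^{cav}$ at affine maps shows that $W^{cav}$ is lower semicontinuous, hence continuous. It also gives the analogue of Morrey's theorem for cavitation: \emph{$I$ is lower semicontinuous in $\Cp$ if and only if}
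\[
 W(F)\le\fint_{B_1}W(Dv)\,\dd x\qquad\text{for all }F\in\Rp\text{ and }v\in\T(F,B_1).
\]

Let us compare \emph{b)} with \cite{MoOl19}. Lipschitz competitors have mean Jacobian $\det F$, so $W^*(F,\det F)\le W^{qc}(F)$. If $W^{qc}$ is polyconvex, then Jensen's inequality gives equality, because the minors of order at most $n-1$ of any $v\in\T(F,B_1)$ have the same means as those of $F$. So at zero porosity we recover the density of \cite{CoDo15,MoOl19}.

We turn to incompressible materials, for which we assume the following.
\begin{enumerate}
\item[(W$_1$)] $W:SL(n)\to[0,\infty)$ is continuous and $c|F|^p\le W(F)\le C|F|^p$. Moreover, $W(FB)/W(F)\to1$ as $B\to I$ in $SL(n)$, uniformly in $F$.
\end{enumerate}
For $\det F>1$ let
\[
 \hat W(F):=\inf\Big\{\fint_{B_1}W(Dv)\,\dd x:\ v\in\T(F,B_1),\ \det Dv=1\text{ a.e.\ in }B_1\Big\},
\]
and for $\det F\ge1$ let $W_1^{cav}(F):=\limsup_{\lambda\searrow1}\hat W(\lambda F)$.

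\begin{theorem}\label{th:incomp}
Let $W$ satisfy {\rm(W$_1$)} and let $\B=\Cp(\Om)\cap W^{1,p}(\Om,\Rn)$. Let $I_1(u)=\int_\Om W(Du)\,\dd x$ if $u\in\B$ and $\det Du=1$ a.e., and $I_1(u)=\infty$ otherwise. The lower semicontinuous envelope of $I_1$ in $L^1(\Om,\Rn)$ is
\[
 I_1^{cav}(u)=\begin{cases}\displaystyle\int_\Om W_1^{cav}(Du)\,\dd x&\text{if }u\in\B\text{ and }\det Du\ge1\text{ a.e.},\\[2mm]\infty&\text{otherwise.}\end{cases}
\]
\end{theorem}

\begin{proof}
We use the weight $w(F)=1+|F|^p$.

\emph{Step 1: properties of $\hat W$.} Let $G\in SL(n)$, $\lambda>1$ and $1-t^n=\lambda^{-n}$. Then $\lambda G\kappa_t$ is a competitor for $\hat W(\lambda G)$, and therefore $\hat W(F)\le C|F|^p$. As $\lambda\searrow1$, the matrices $\lambda D\kappa_t\in SL(n)$ tend to $I$ in $L^p(B_1)$. So (W$_1$) gives a function $\omega$, with $\omega(\lambda)\to0$ as $\lambda\searrow1$, such that
\begin{equation}\label{eq:omega}
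 \hat W(\lambda G)\le(1+\omega(\lambda))\,W(G)\qquad\text{for all }G\in SL(n).
\end{equation}

Consider a rank-one segment in $\{\det>1\}$. The standard piecewise affine laminate with affine boundary values can be taken with all its gradients close to the segment. Applying Lemma \ref{le:insert} in each of its pieces shows that $\hat W$ is rank-one convex in $\{\det>1\}$. Hence it is continuous there.

\emph{Step 2: restoring incompressibility.} Let $u$ be in $\Cp$, with $Du\in L^p(U)$ and $\essinf_U\det Du>1$ for a bounded open set $U$. By Theorem \ref{th:density}, it is a strong limit of piecewise affine modifications whose Jacobians stay above a constant larger than one. By Step 1, the integrals of $\hat W$ converge. Applying Lemma \ref{le:insert} in each piece, we get for every $\ve>0$ an $\ve$-modification $\tilde u$ with
\begin{equation}\label{eq:restore}
 \det D\tilde u=1\ \text{ a.e.\ in }U,\qquad\int_UW(D\tilde u)\,\dd x\le\int_U\hat W(Du)\,\dd x+\ve .
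\end{equation}

\emph{Step 3: upper bound.} If $u\in\B$ and $\det Du\ge1$, apply \eqref{eq:restore} to $\lambda u$ in $\Om$. Then let $\lambda\searrow1$ and $\ve\to0$, using $\hat W(\lambda Du)\le C|Du|^p$ and Fatou's lemma.

\emph{Step 4: lower bound.} We blow up as in Proposition \ref{pr:lower}. We obtain $\bar u_k\to Fx$ with $\det D\bar u_k=1$ and $W(D\bar u_k)\,\dd x\weakcs e\,\dd x$. Lemma \ref{le:uniform} gives $\det F\ge1$, so the limit deformation is in $\B$. It remains to show that $W_1^{cav}(F)\le e$.

Fix $\lambda\in(1,2)$ and $\delta>0$ with $(1-\delta)\lambda^n>1$. Let $v_k\in\T(F,T')$ be given by Proposition \ref{pr:cutoff}\,\emph{a)}. Step 2 applies to $\lambda v_k$ in $T'$ and produces competitors for $\hat W(\lambda F)$. Using \eqref{eq:omega} where $v_k=\bar u_k$, and the growth of $\hat W$ elsewhere, we find
\[
 \hat W(\lambda F)\,|T'|\le\limsup_{k\to\infty}\int_{T'}\hat W(\lambda Dv_k)\,\dd x\le(1+\omega(\lambda))\,e\,|T'|+C|F|^p\,|T'\setminus T| .
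\]
We let $|T'\setminus T|\to0$ and then $\lambda\searrow1$.
\end{proof}

Finally, we return to the model for nematic elastomers of \cite{BaDe15,BaHeMo17,MoOl19}, in the setting (B2). As in \cite{MoOl19}, the director $\vn$ is defined in the region enclosed by the deformed boundary, which is $b(\Om)$ and now includes the cavities. Let $V(z,\xi)\ge0$ be defined and continuous for $z\in\mS^{n-1}$ and $\xi\in(T_z\mS^{n-1})^n$, with $c|\xi|^s-C\le V(z,\xi)\le C(1+|\xi|^s)$. Its tangential quasiconvexification $V^{tqc}(z,\xi)$ is the infimum of $\fint_{B_1}V(z,\xi+D\varphi)\,\dd y$ over $\varphi\in W^{1,\infty}_0(B_1,T_z\mS^{n-1})$. By \cite{DaFoMaTr99,AlLe01}, the relaxation of $\int V(\vn,D\vn)\,\dd y$ among sphere-valued $W^{1,s}$ maps is $\int V^{tqc}(\vn,D\vn)\,\dd y$.

\begin{theorem}\label{th:nematic}
Let $s>n$, let $V$ be as above, and let $\B$ be as in {\rm(B2)}. Let $W:\Rp\times\mS^{n-1}\to[1,\infty)$ satisfy {\rm(W)}, with $\mS^{n-1}$ in place of $\Rn$ and a fixed unit vector in place of $0$. Consider the functional
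\[
 \int_\Om W(Du,\vn\circ u)\,\dd x+\int_{b(\Om)}V(\vn,D\vn)\,\dd y,\qquad(u,\vn)\in\B\times W^{1,s}(b(\Om),\mS^{n-1}),
\]
extended by infinity to $L^1(\Om,\Rn)\times L^1(b(\Om),\Rn)$. Its lower semicontinuous envelope is obtained by replacing $W$ with $W^{cav}$ and $V$ with $V^{tqc}$.
\end{theorem}

\begin{proof}
By Proposition \ref{pr:INV}, all maps in $\B$ take values in $b(\Om)$. For a fixed $\vn\in W^{1,s}$, which is uniformly continuous, the integrand $W(F,\vn(y))$ satisfies (W) for $y\in b(\Om)$. Only these values of $y$ enter the proofs, so Theorem \ref{th:main}\,\emph{a)} applies to it.

If $\vn_j\to\vn$ in $L^1$ with bounded energy, then $\vn_j\to\vn$ uniformly, because $s>n$. Hence, for every sequence $u_j\in\B$,
\[
 \int_\Om W(Du_j,\vn_j\circ u_j)\,\dd x=(1+o(1))\int_\Om W(Du_j,\vn\circ u_j)\,\dd x .
\]
The lower bounds for the two terms therefore add up, and their recovery sequences can be chosen independently.
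\end{proof}

\end{document}
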